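\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\veps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Entropy of Lagrangian Self-Shrinking Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study oriented Lagrangian self-shrinkers in $\C^2$, and prove that every such shrinker other than a plane has entropy at least $\sqrt{2\pi/e}$, with equality only for the round cylinder. This verifies the entropy conjecture of Colding and Minicozzi for this class of surfaces, with no assumption on the genus or the ends. In particular, we obtain the optimal constant in White's regularity theorem for oriented Lagrangian mean curvature flow in $\C^2$, and the sharp lower bound for the entropy of closed oriented Lagrangian surfaces. The main step is to show that an asymptotically conical oriented Lagrangian shrinker of entropy less than $2$ is a plane.
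\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Singularities of the mean curvature flow are modelled on self-shrinkers, and the entropy $\lambda$ of T.~Colding and W.~Minicozzi \cite{cm-generic} measures how complicated such a model is. Entropy decreases along the flow, so it restricts the singularities that a given initial condition can form. A plane has entropy $1$, and B.~White's regularity theorem \cite{white-reg} shows that every other shrinker has entropy at least $1+\veps$ for some $\veps>0$. For surfaces in $\R^3$ the start of the list is known. Following work of Colding, T.~Ilmanen, Minicozzi and White on closed shrinkers \cite{cimw}, J.~Bernstein and L.~Wang \cite{bw-top} proved that the three lowest entropies are those of the plane, the round sphere and the round cylinder:
\[ 1 \, < \, \frac{4}{e} \, < \, \Lambda := \sqrt{\frac{2\pi}{e}} \, \approx \, 1.52. \]
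Their proof relies on the two-sidedness of a hypersurface and on mean convexity, neither of which is available in higher codimension. Colding and Minicozzi have nevertheless conjectured \cite{cm-complexity} that, in dimensions up to four, the generalised round cylinders are the shrinkers of lowest entropy in every codimension. S.~Wang \cite{swang} has recently shown that a non-round shrinking two-sphere in any codimension has entropy greater than $4/e$, but for surfaces of general topology the conjecture is open even in $\R^4$.

Here we take up this question for Lagrangian surfaces in $\C^2$, a class which is preserved by the flow. If the Maslov class vanishes, A.~Neves \cite{neves} has shown that tangent flows are unions of special Lagrangian cones, so the interesting shrinkers are those with non-zero Maslov class. The round sphere is not Lagrangian, whereas the cylinder
\[ Z \, := \, S^1(\sqrt2)\times\R \, \subset \, \C\times\C \]
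is, and so the conjecture predicts that $Z$ has the least entropy after the plane. Our first main result confirms this for oriented surfaces.

\begin{theorem}\label{thm-main}
Let $\Sigma$ be an oriented Lagrangian shrinker in $\C^2$ which is not a plane. Then
\[ \lambda(\Sigma) \, \geq \, \Lambda, \]
with equality if and only if $\Sigma$ is the image of $Z$ under a unitary transformation.

Additionally, there exists $\veps_0>0$ such that no oriented Lagrangian shrinker in $\C^2$ has entropy in the interval $(\Lambda,\Lambda+\veps_0)$.
\end{theorem}

Related results have been obtained for other functionals and under stability assumptions. J.~Lee and E.~Yeon \cite{lee-yeon} proved that the Clifford torus has the least area among closed oriented Lagrangian shrinkers in $\C^2$. J.~Li and Y.~Zhang \cite{li-zhang} showed that a closed Lagrangian shrinker with $b_1\geq2$ is unstable under Lagrangian variations, and the stability of non-compact Lagrangian shrinking surfaces is studied in \cite{stability}. Instability is useful in the closed case, because a perturbation with lower entropy must go on to form a singularity. A perturbation of a non-compact shrinker may instead flow smoothly for all time, so the essential difficulty is to rule out shrinkers with conical ends. We do this under a much weaker entropy bound.

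\begin{theorem}\label{thm-conical}
Let $\Sigma$ be an asymptotically conical, oriented Lagrangian shrinker in $\C^2$ with $\lambda(\Sigma)<2$. Then $\Sigma$ is a plane.
\end{theorem}

Bernstein and Wang \cite{bw-top} show that conical shrinking hypersurfaces of low entropy are topologically simple by flowing them. Our argument is different, and the topological statement it gives does not involve the shrinker equation at all.

\begin{theorem}\label{thm-topology}
Let $\Sigma\subset\C^2$ be a connected, embedded, oriented Lagrangian surface which is asymptotic to a cone $C$ with $\lambda(C)<2$. Then $\Sigma$ is diffeomorphic to $\R^2$.
\end{theorem}

The constant $2$ cannot be increased in either theorem, as is shown by a transverse pair of Lagrangian planes and by the Lawlor neck respectively. Orientability is also necessary in both: the shrinking M\"obius band of Y-I.~Lee and M-T.~Wang \cite{lee-wang} has entropy less than $2$ (Remark \ref{rem-mobius}). We do not determine whether Theorem \ref{thm-main} holds for non-orientable surfaces, or in higher dimensions.

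Finally, we apply Theorem \ref{thm-main} to the flow. The lower bound below is a Lagrangian counterpart of the sharp entropy bound for closed hypersurfaces \cite{bw-sharp,zhu}, although in our setting the infimum is not attained.

\begin{theorem}\label{thm-flow}
Let $L_t$, $t\in[0,T)$, be an oriented Lagrangian mean curvature flow in $\C^2$ with finite entropy. Then every point $(x_0,T)$ with Gaussian density less than $\Lambda$ is regular. At a singular point with density less than $\Lambda+\veps_0$, every tangent flow is a shrinking round cylinder.

Additionally, every closed oriented Lagrangian surface $L\subset\C^2$ satisfies $\lambda(L)>\Lambda$. In both statements, $\Lambda$ cannot be replaced by a larger constant.
\end{theorem}

Section \ref{sec-prelim} collects the background on entropy, Lagrangian surfaces and Legendrian links. In Section \ref{sec-cones} we prove that the link of any cone of entropy less than $2$ is slice, and deduce Theorem \ref{thm-topology}. The remaining theorems are proven in Section \ref{sec-shrinkers}.

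\section{Preliminaries}\label{sec-prelim}

\subsection{Entropy and Singularities of MCF}

Throughout, surfaces and flows are smooth, properly immersed and without boundary unless we say otherwise, and area is counted with multiplicity. For $y\in\R^4$ and $\tau>0$, put
\[ \Phi_{y,\tau}(x) := \frac{1}{4\pi\tau}e^{-\frac{|x-y|^2}{4\tau}}, \qquad F_{y,\tau}(\Sigma) := \int_\Sigma \Phi_{y,\tau}\,d\mathcal{H}^2. \]
The \textbf{entropy} of $\Sigma$ is $\lambda(\Sigma):=\sup_{y,\tau}F_{y,\tau}(\Sigma)$. It is invariant under rigid motions and dilations, it is lower semicontinuous under convergence of measures, and it bounds the area ratios of $\Sigma$. Letting $\tau\to0$ shows that $\lambda(\Sigma)\geq1$, and that a surface with $\lambda(\Sigma)<2$ is embedded.

If $M_t$ is a mean curvature flow (MCF) of finite entropy, then by Huisken's monotonicity formula \cite{huisken}, $F_{x_0,T-t}(M_t)$ is non-increasing for $t<T$. Its limit $\Theta(x_0,T)$ as $t\to T$ is the \textbf{Gaussian density}. A \textbf{shrinker} is a non-empty surface satisfying
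\[ \vec H \, = \, -\tfrac12 x^\perp, \]
or equivalently one for which $\sqrt{-t}\,\Sigma$ is a MCF. We may assume that all shrinkers have finite entropy. Any sequence of parabolic rescalings of $M_t$ about $(x_0,T)$, with factors tending to infinity, subconverges to a Brakke flow $\sqrt{-t}\,V$, where $V$ is an integral varifold solving the shrinker equation and $F_{0,1}(V)=\Theta(x_0,T)$ \cite{ilmanen,white-strat}. This limit is a \textbf{tangent flow}.

For a shrinker, $y\in\R^4$ and $a>-1$, we have the identity
\begin{equation}\label{eq-path}
\frac{d}{ds}F_{sy,1+as^2}(\Sigma) \, = \, -\frac{s}{2(1+as^2)^2}\int_\Sigma |asx^\perp+y^\perp|^2\,\Phi_{sy,1+as^2}\,d\mathcal{H}^2, \qquad s\in[0,1].
\end{equation}
This is the computation in \cite[Lemma 7.10]{cm-generic}. It uses only the first variation formula, and so it holds in any codimension and for varifolds. It follows that $\lambda(\Sigma)=F_{0,1}(\Sigma)$. For a smooth shrinker it also follows that
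\begin{equation}\label{eq-equality}
F_{y,\tau}(\Sigma)=F_{0,1}(\Sigma) \quad\implies\quad y^\perp\equiv0 \,\text{ and }\, (\tau-1)\vec H\equiv0.
\end{equation}
Each component of a shrinker is a shrinker, and $F_{0,1}$ is additive. Therefore a shrinker with entropy less than $2$ is connected.

We will use three further results. A point $(x_0,T)$ is \textbf{regular} if the second fundamental form and its derivatives are bounded in a backwards parabolic neighbourhood of it, and \textbf{singular} otherwise.

\begin{theorem}[White's Regularity Theorem \cite{white-reg}]\label{thm-white}
There exists $\veps_W>0$ such that, for a MCF of surfaces in $\R^4$ with finite entropy, every point with $\Theta<1+\veps_W$ is regular. In particular, a shrinker with entropy less than $1+\veps_W$ is a plane. If a sequence of smooth flows converges as Brakke flows to a smooth embedded flow of multiplicity one, then the convergence is locally smooth.
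\end{theorem}

An integral varifold is \textbf{cyclic mod 2} if the associated flat chain mod $2$ has no boundary. Smooth surfaces have this property, and the triple junction of three half-planes does not.

\begin{theorem}[White \cite{white-cyclic}]\label{thm-cyclic}
Being cyclic mod $2$ is preserved under limits of integral varifolds with locally bounded mass and first variation. If a sequence of smooth flows converges to an integral Brakke flow, then almost every time slice of the limit is cyclic mod $2$.
\end{theorem}

\begin{theorem}[Rigidity of Cylinders \cite{cm-complexity,cm-regularity}]\label{thm-rigid}
Suppose that shrinkers $\Sigma_j\subset\R^4$ of uniformly bounded entropy converge locally smoothly, with multiplicity one, to a round cylinder. Then $\Sigma_j$ is a round cylinder for all large $j$.
\end{theorem}

Theorem \ref{thm-rigid} is needed only for the existence of $\veps_0$.

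\subsection{Lagrangian Surfaces}

Let $J$ and $\omega=\langle J\cdot,\cdot\rangle$ be the standard complex structure and symplectic form of $\C^2$. A surface is \textbf{Lagrangian} if $\omega$ restricts to zero on it, in which case $J$ interchanges its tangent and normal bundles. MCF preserves the class of closed Lagrangian surfaces \cite{smoczyk}. On an oriented Lagrangian surface, $dz_1\wedge dz_2$ restricts to $e^{i\theta}$ times the area form, where the \textbf{Lagrangian angle} $\theta$ is defined modulo $2\pi$, and $\vec H=J\nabla\theta$.

On a Lagrangian shrinker we therefore have $\nabla\theta=\frac12(Jx)^T$. Writing $\Phi:=\Phi_{0,1}$ and using that $J$ is skew,
\begin{equation}\label{eq-theta}
\dv_\Sigma\left(\Phi\,\nabla\theta\right) \, = \, \tfrac12\Phi\left(\langle\vec H,Jx\rangle-\tfrac12\langle x^T,Jx\rangle\right) \, = \, -\tfrac14\Phi\,\langle x,Jx\rangle \, = \, 0.
\end{equation}

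If $(e_1,e_2)$ is an oriented frame of a Lagrangian plane, then $(e_1,e_2,Je_1,Je_2)$ is negatively oriented in $\C^2$. Hence $J$ is an orientation-reversing isomorphism from the tangent bundle to the normal bundle. For a closed, connected, embedded, oriented Lagrangian surface, this shows that the self-intersection number, which vanishes, is equal to $-\chi$. Such a surface is therefore a torus.

We also note that a round shrinking cylinder is Lagrangian only if it is a unitary image of $Z$. Indeed, if $e$ spans its axis, then the plane of its circle is orthogonal to both $e$ and $Je$.

\subsection{Cones and Legendrian Links}

By a \textbf{link} we mean a non-empty, closed, smoothly embedded $1$-manifold $K\subset S^3$. A surface $\Sigma$ is \textbf{asymptotically conical} if, as $\rho\to0$, the surfaces $\rho\Sigma$ converge locally smoothly in $\C^2\setminus\{0\}$, with multiplicity one, to the cone $C$ over a link $K$. In this case $\lambda(C)\leq\lambda(\Sigma)$.

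If $\Sigma$ is Lagrangian then so is $C$, and $K$ is \textbf{Legendrian}: it is everywhere orthogonal to the Reeb vector field $Jx$. The \textbf{Thurston--Bennequin invariant} $\tb(K)$ of an oriented Legendrian link is the total linking number of $K$ with its push-off along $Jx$.

\begin{theorem}[Slice--Bennequin Inequality]\label{thm-sb}
Let $K\subset S^3$ be an oriented Legendrian link, and let $S\subset\overline{B}{}^4$ be a compact, oriented, smoothly and properly embedded surface with no closed components, whose oriented boundary is $K$. Then
\[ \tb(K) \, \leq \, -\chi(S). \]
\end{theorem}

This is due to L.~Rudolph \cite{rudolph1,rudolph2}, and rests on work of P.~Kronheimer and T.~Mrowka \cite{km}. The form for links follows by applying the inequality for closed braids in \cite{rudolph1} to the two transverse push-offs of $K$, whose self-linking numbers have average $\tb(K)$.

\section{Cones of Low Entropy in $\C^2$}\label{sec-cones}

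We call a link \textbf{slice} if its components bound disjoint, smoothly and properly embedded discs in $\overline{B}{}^4$. In this section we show that cones of entropy less than $2$ have slice links. The Lagrangian condition is not used until Section \ref{sub-fillings}.

\subsection{Entropy and Conformal Length}

The \textbf{conformal length} of a link $K$, in the sense of P.~Li and S-T.~Yau \cite{li-yau}, is the supremum of the lengths of its images under the conformal group of $S^3$. Explicitly,
\[ \ell_c(K) \, := \, \sup_{r\geq0,\; e\in S^3}\,\int_K\frac{d\mathcal{H}^1(x)}{\cosh r-\sinh r\,\langle e,x\rangle}. \]
Comparisons between entropy and conformal volume have been studied by Bernstein \cite{bernstein}. The one that we need follows from writing the Poisson kernel as an average of Gaussians.

\begin{lemma}\label{lem-conformal}
If $C$ is the cone over a link $K$, then $\ell_c(K)\leq2\pi\lambda(C)$.
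\end{lemma}

\begin{proof}
Fix $r$ and $e$, and put $y:=(\sinh r)e$ and $c:=\cosh r$. The measure $dm:=(4\pi)^{-1/2}\tau^{-3/2}e^{-1/(4\tau)}d\tau$ on $(0,\infty)$ has total mass $1$, and
\[ \int_0^\infty\Phi_{y,\tau}(x)\,dm(\tau) \, = \, \frac{1}{2\pi}\left(1+|x-y|^2\right)^{-\frac32}. \]
We integrate this over $C$ in polar coordinates, noting that $1+|y|^2=c^2$:
\begin{align*}
2\pi\lambda(C) \, &\geq \, \int_K\int_0^\infty\frac{\rho\,d\rho}{\left(\rho^2-2\langle y,x\rangle\rho+c^2\right)^{3/2}}\,d\mathcal{H}^1(x) \, = \, \int_K\frac{d\mathcal{H}^1(x)}{c-\langle y,x\rangle}.
\end{align*}
For the last step, if $|b|<c$ then $(b\rho-c^2)(c^2-b^2)^{-1}(\rho^2-2b\rho+c^2)^{-1/2}$ is a primitive of $\rho(\rho^2-2b\rho+c^2)^{-3/2}$. Taking the supremum over $r$ and $e$ gives the result.
\end{proof}

\subsection{Minimal Discs in Hyperbolic Space}

The following is the key lemma of the paper.

\begin{lemma}\label{lem-slice}
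A link $K\subset S^3$ with $\ell_c(K)<4\pi$ is slice.
\end{lemma}

The idea of the proof is to place $K$ on a large sphere in hyperbolic space $\Hy^4$, and to span each component by a minimal disc. As in the work of T.~Ekholm, White and D.~Wienholtz \cite{eww}, and its extension to curved spaces by J.~Choe and R.~Gulliver \cite{choe-gulliver}, the density of the union of these discs at a point is controlled by the angle which the boundary subtends there. We use hyperbolic space because this angle is then controlled in turn by the conformal length. An angle less than $4\pi$ leaves no room for branch points or intersections.

Fix $o\in\Hy^4$, identify $S^3$ with the unit sphere of $T_o\Hy^4$, and let $B_R$ be the open ball of radius $R$ about $o$. Define
\[ K_R \, := \, \{\exp_o(Rx) : x\in K\} \, \subset \, \p B_R, \]
so that the length element $d\sigma$ of $K_R$ is $\sinh R$ times that of $K$. For $p\in B_R$, write $d_p$ for the distance from $p$. Let $\alpha_R(p)$ be the length of the radial projection of $K_R$ to the unit sphere of $T_p\Hy^4$. If $\mathbf{t}$ is the unit tangent of $K_R$, then
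\begin{equation}\label{eq-angle}
\alpha_R(p) \, = \, \int_{K_R}\frac{\sqrt{1-\langle\mathbf{t},\nabla d_p\rangle^2}}{\sinh d_p}\,d\sigma.
\end{equation}

\begin{lemma}\label{lem-angle}
If $\ell_c(K)<4\pi$ and $R$ is sufficiently large, then $\alpha_R(p)<4\pi$ for every $p\in B_R$.
\end{lemma}

\begin{proof}
Choose $D>0$ such that $\ell_c(K)\coth D<4\pi$. We argue separately for points at distance at least $D$ from $K_R$, and for the remaining points.

\emph{Points far from $K_R$.} Write $p=\exp_o(re)$. By the hyperbolic law of cosines, at the point $\exp_o(Rx)$ we have
\begin{align*}
\cosh d_p \, &= \, \cosh R\cosh r-\sinh R\sinh r\,\langle e,x\rangle \, \geq \, \sinh R\left(\cosh r-\sinh r\,\langle e,x\rangle\right).
\end{align*}
Therefore, if $d_p\geq D$ on $K_R$, then for any value of $R$,
\[ \alpha_R(p) \, \leq \, \coth D\int_{K_R}\frac{d\sigma}{\cosh d_p} \, \leq \, \ell_c(K)\coth D \, < \, 4\pi. \]

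\emph{Points near $K_R$.} Suppose for a contradiction that there are $R_j\to\infty$, $p_j\in B_{R_j}$ and $q_j\in K_{R_j}$ with $d(p_j,q_j)\leq D$ and $\alpha_{R_j}(p_j)\geq4\pi$. Fix a large number $S$, and let $\Gamma_j$ be the arc of $K_{R_j}$ of length $2S$ with midpoint $q_j$.

We first estimate the contribution of $K_{R_j}\setminus\Gamma_j$ to (\ref{eq-angle}). Below, $c$ and $c'$ are positive constants depending only on $K$ and $D$. The law of cosines gives
\[ \cosh d\left(\exp_o(Rx),\exp_o(Rx')\right) \, = \, 1+\tfrac12\sinh^2R\,|x-x'|^2, \]
and the triangle inequality gives $\cosh d_{p_j}\geq e^{-D}\cosh d_{q_j}$. Since $K$ is compact and embedded, intrinsic and extrinsic distances are comparable on each of its components. So at a point on the same component as $q_j$, at intrinsic distance $\sigma\geq S$ from it, we have $\sinh d_{p_j}\geq c\sigma^2$. The other components have total length at most $c'\sinh R_j$, and on them $\sinh d_{p_j}\geq c\sinh^2R_j$ for large $j$. The contribution of $K_{R_j}\setminus\Gamma_j$ is therefore at most
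\begin{equation}\label{eq-tail}
\frac{2}{cS}+\frac{c'}{c\sinh R_j}.
\end{equation}

To estimate the contribution of $\Gamma_j$, we use the following fact. For a $C^2$ arc in $\R^4\setminus\{0\}$ with total curvature $\kappa$, the radial projection to $S^3$ has length at most $\pi+\kappa$. Indeed, by Crofton's formula this length is $\pi$ times the average number of zeros on the arc of a linear function of unit norm, while $\kappa$ is $\pi$ times the average number of critical points. The claim follows from Rolle's theorem.

Now work in the Poincar\'e ball model centred at $p_j$, in which hyperbolic and Euclidean radial projection agree. The arcs $\Gamma_j$ lie in a fixed compact subset of the ball. After passing to a subsequence, the spheres $\p B_{R_j}$ converge locally smoothly to a horosphere. The geodesic curvature of $\Gamma_j$ within $\p B_{R_j}$ is $O(1/\sinh R_j)$, so the arcs subconverge in $C^2$ to a geodesic segment of this horosphere, that is, to an arc of a horocycle. In our model this is an embedded arc of a Euclidean circle, and so it has total curvature less than $2\pi$. Hence $\Gamma_j$ contributes at most $3\pi$ to (\ref{eq-angle}) for large $j$. Together with (\ref{eq-tail}), this contradicts $\alpha_{R_j}(p_j)\geq4\pi$ if $S$ was chosen large enough.
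\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-slice}]
Fix $R$ as in Lemma \ref{lem-angle}. By Morrey's solution of the Plateau problem \cite{morrey}, each component of $K_R$ bounds a conformal harmonic map $u_i:\overline{\mathbb{D}}\to\Hy^4$, which takes $\p\mathbb{D}$ homeomorphically onto that component. These maps are smooth up to the boundary \cite{heinz-hildebrandt}, and are immersions away from isolated branch points.

Since $\nabla^2\cosh d_o=(\cosh d_o)\,g$, the function $\cosh d_o\circ u_i$ is subharmonic and non-constant, and it equals $\cosh R$ on $\p\mathbb{D}$. By the strong maximum principle and the Hopf lemma, $u_i(\mathbb{D})\subset B_R$ and the outward derivative of $d_o\circ u_i$ is positive on $\p\mathbb{D}$. So there are no boundary branch points, and the discs meet $\p B_R$ transversely.

Let $M$ be the disjoint union of these discs, and let $p\in B_R$. Denote by $m(p)$ the number of preimages of $p$ in $M$, where a branch point of order $b$ is counted $b+1$ times. Consider the vector field $X:=\nabla d_p/\sinh d_p$. Using $\nabla^2d_p=\coth d_p\,(g-dd_p\otimes dd_p)$, we find
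\[ \dv_MX \, = \, \frac{2\cosh d_p}{\sinh^2d_p}\left(1-|\nabla^Md_p|^2\right) \, \geq \, 0. \]
Apply the divergence theorem on the minimal surface $M\cap\{d_p\geq\eta\}$, and let $\eta\to0$. The flux of $X$ through $\{d_p=\eta\}$ tends to $2\pi m(p)$. The outward unit conormal $\nu$ along $K_R$ is orthogonal to $\mathbf{t}$, so by (\ref{eq-angle}),
\[ 2\pi m(p) \, \leq \, \int_{K_R}\frac{\langle\nabla d_p,\nu\rangle}{\sinh d_p}\,d\sigma \, \leq \, \alpha_R(p) \, < \, 4\pi. \]
Therefore $m(p)\leq1$ for all $p\in B_R$, which means that the discs are unbranched, embedded and pairwise disjoint. The exponential map at $o$ and a dilation identify $(\overline{B}_R,K_R)$ with $(\overline{B}{}^4,K)$, so $K$ is slice.
\end{proof}

\subsection{Lagrangian Surfaces with Conical Ends}\label{sub-fillings}

We now combine Lemma \ref{lem-slice} with the slice--Bennequin inequality. The computation of $\tb$ below is the standard one for Lagrangian fillings, see B.~Chantraine \cite{chantraine}. We include it because our surfaces are only asymptotically conical.

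\begin{proof}[Proof of Theorem \ref{thm-topology}]
Let $K$ be the link of $C$, and let $k\geq1$ be its number of components. For small $\rho$, the surface $\Sigma_0:=\rho\Sigma\cap\overline{B}{}^4$ is a compact oriented Lagrangian surface meeting $S^3$ transversely, and $\rho\Sigma$ is obtained from it by attaching a collar to each boundary circle. In particular $\Sigma_0$ is connected; let $g$ be its genus. As $\rho\to0$, the link $\p\Sigma_0$ converges smoothly to $K$, and its outward unit conormal $\nu$ converges to the position vector $x$. Give $K$ the boundary orientation.

Extend $\nu$ to a tangent vector field $W$ on $\Sigma_0$ with non-degenerate zeros. The signed count of these zeros is $\chi(\Sigma_0)$. Since $J:T\Sigma_0\to N\Sigma_0$ reverses orientation, the signed count of zeros of the normal field $JW$ is $-\chi(\Sigma_0)$. This is the intersection number of $\Sigma_0$ with its push-off along $JW$, and so it equals the linking number of $\p\Sigma_0$ with its push-off in the framing determined by $J\nu$. For small $\rho$, this framed link is isotopic to $K$ with the framing $Jx$. Hence
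\[ \tb(K) \, = \, -\chi(\Sigma_0) \, = \, 2g+k-2. \]

On the other hand, by Lemmas \ref{lem-conformal} and \ref{lem-slice}, $K$ bounds $k$ disjoint embedded discs. We may orient each of them to agree with the orientation of $K$, and then Theorem \ref{thm-sb} gives $\tb(K)\leq-k$. It follows that $g+k\leq1$, so $g=0$ and $k=1$. Thus $\Sigma_0$ is a disc, and $\Sigma$ is diffeomorphic to $\R^2$.
\end{proof}

\section{Lagrangian Shrinkers of Low Entropy in $\C^2$}\label{sec-shrinkers}

We now turn to shrinkers. After showing that those of entropy less than $2$ fall into three types, we prove that only one of these types can contain a non-planar shrinker of least entropy.

\subsection{Limits and Ends}

The two lemmas of this subsection use standard dimension-reduction arguments (compare \cite{white-strat,bw-top}).

\begin{lemma}\label{lem-limit}
Let $L^j_t$ be oriented Lagrangian mean curvature flows in $\C^2$ with uniformly bounded entropy, defined on time intervals exhausting $(-\infty,0)$. Assume that they converge as Brakke flows to $\sqrt{-t}\,V$, where $V$ is an integral varifold solving the shrinker equation and $0<F_{0,1}(V)<2$.

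Then $V$ is a smooth, embedded, orientable Lagrangian shrinker of multiplicity one, and the convergence is locally smooth.
\end{lemma}

\begin{proof}
The varifold $V$ has locally bounded mean curvature, and its density at every point is at most $\lambda(V)=F_{0,1}(V)<2$. Any tangent cone of $V$ is therefore a stationary integral cone with density less than $2$ at every point. Its link is a geodesic net in $S^3$ \cite{allard-almgren}, in which every edge has multiplicity one and every vertex has valence three.

By Theorem \ref{thm-cyclic} and self-similarity, $V$ is cyclic mod $2$, and hence so are its iterated tangent cones. The net therefore has no vertices, so it is a union of great circles, and by the density bound there is only one. Thus $V$ has density $1$ at each point of its support, and it is smooth and embedded by Allard's theorem \cite{allard}.

The convergence is then locally smooth by Theorem \ref{thm-white}. So $V$ is Lagrangian. It is also orientable, since every compact piece of it is diffeomorphic to a piece of some $L^j_{-1}$.
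\end{proof}

The lemma applies to tangent flows at points of density less than $2$. It also applies to a sequence of oriented Lagrangian shrinkers $\Sigma_j$ with $\sup_j\lambda(\Sigma_j)<2$. In this case Allard's compactness theorem provides a subsequential limit $V$, and the uniform bound on area ratios gives
\begin{equation}\label{eq-continuity}
\lambda(\Sigma_j) \, = \, F_{0,1}(\Sigma_j) \, \longrightarrow \, F_{0,1}(V) \, = \, \lambda(V).
\end{equation}

\begin{lemma}\label{lem-ends}
Let $\Sigma$ be an oriented Lagrangian shrinker in $\C^2$ with $\lambda(\Sigma)<2$. Then at least one of the following holds:
\begin{enumerate}
\item $\Sigma$ is compact;
\item $\Sigma$ is asymptotically conical;
\item $\lambda(\Sigma)\geq\Lambda$, with equality only if $\Sigma$ is a unitary image of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the flow $\sqrt{-t}\,\Sigma$ at a point $(y,0)$ with $y\neq0$. Its Gaussian density there is
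\begin{equation}\label{eq-density}
\Theta(y,0) \, = \, \lim_{s\to\infty}F_{sy,1}(\Sigma) \, \leq \, F_{0,1}(\Sigma),
\end{equation}
and $F_{sy,1}(\Sigma)$ is non-increasing in $s\geq0$ by (\ref{eq-path}). Since the flow is invariant under parabolic dilations about the origin, any tangent flow at $(y,0)$ is invariant under translations along $y$ \cite{white-strat}. By Lemma \ref{lem-limit}, it is either empty or generated by $\Gamma\times\R y$, where $\Gamma$ is a connected, properly embedded shrinking curve in $y^\perp\cong\R^3$. Such a curve is planar, by uniqueness for the ODE which it satisfies. It is therefore a line or the circle of radius $\sqrt2$ \cite{abresch-langer}.

Suppose first that the circle occurs for some $y$. Then $\Theta(y,0)=\Lambda$, and so $\lambda(\Sigma)\geq\Lambda$ by (\ref{eq-density}). If equality holds, then $F_{y,1}(\Sigma)=F_{0,1}(\Sigma)$, and (\ref{eq-equality}) shows that $\Sigma$ is invariant under translations along $y$. In this case the flow coincides with its tangent flow at $(y,0)$, so $\Sigma$ is a round cylinder. As it is Lagrangian, (3) holds.

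Otherwise, $\Theta(y,0)\in\{0,1\}$ for all $y\neq0$, and these points are regular by Theorem \ref{thm-white}. So as $t\to0$, the surfaces $\sqrt{-t}\,\Sigma$ converge locally smoothly in $\C^2\setminus\{0\}$ to a limit $C$. This limit is invariant under dilations, and it is embedded with multiplicity one since the densities are at most $1$. If $C$ is empty then (1) holds, and if not then (2) holds.
\end{proof}

\subsection{The Asymptotically Conical Case}

\begin{proof}[Proof of Theorem \ref{thm-conical}]
Since $\lambda(\Sigma)<2$, the shrinker $\Sigma$ is connected and embedded, and its asymptotic cone has entropy less than $2$. By Theorem \ref{thm-topology} it is simply connected, so the Lagrangian angle lifts to a real-valued function $\theta$.

Let $\phi_R$ be a cutoff function which equals $1$ for $|x|\leq R$, vanishes for $|x|\geq R+1$, and has gradient at most $2$. Multiplying (\ref{eq-theta}) by $\phi_R\arctan\theta$ and integrating by parts gives
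\[ \int_\Sigma\frac{|\nabla\theta|^2}{1+\theta^2}\,\phi_R\,\Phi\,d\mathcal{H}^2 \, = \, -\int_\Sigma\arctan\theta\,\langle\nabla\theta,\nabla\phi_R\rangle\,\Phi\,d\mathcal{H}^2. \]
The right-hand side tends to $0$ as $R\to\infty$, since $|\nabla\theta|\leq|x|/2$ and $\Sigma$ has quadratic area growth. Hence $\vec H=J\nabla\theta=0$, and so $x^\perp=0$. Thus $\Sigma$ is a smooth embedded cone, which must be a plane.
\end{proof}

\begin{remark}\label{rem-mobius}
The surface
\[ \left\{\left(\cosh\mu\,e^{2i\varphi},\,\sqrt2\sinh\mu\,e^{-i\varphi}\right) : \mu\geq0,\ \varphi\in[0,2\pi]\right\} \]
is an asymptotically conical Lagrangian shrinker, diffeomorphic to a M\"obius band \cite{lee-wang}. Putting $u=\sinh\mu$, its area element is $\sqrt2(2+3u^2)\,d\mu\,d\varphi$, and $|x|^2=1+3u^2$. Its entropy is therefore
\[ \frac{e^{-1/4}}{\sqrt2}\int_0^\infty\frac{2+3u^2}{\sqrt{1+u^2}}\,e^{-\frac{3u^2}{4}}\,du \, \leq \, \frac{e^{-1/4}}{\sqrt2}\int_0^\infty(2+2u^2)\,e^{-\frac{3u^2}{4}}\,du \, < \, 1.9. \]
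So Theorems \ref{thm-conical} and \ref{thm-topology} both fail for non-orientable surfaces.
\end{remark}

\subsection{The Compact Case}

Compact shrinkers are dealt with by the perturbation strategy of \cite{cm-generic,cimw}, using the unstable direction found by Li and Zhang \cite{li-zhang}. We recall two formulae for a compact Lagrangian shrinker $\Sigma$. Norms and inner products are those of $L^2(\Phi\,d\mathcal{H}^2)$.

Firstly, let $\Sigma_s$ be a variation of $\Sigma$ with normal velocity $V$, and put $G(s,y,\tau):=F_{y,\tau}(\Sigma_s)$. Then $(0,0,1)$ is a critical point of $G$, and the Hessian of $G$ there, evaluated on a vector $(a,y,h)$, is
\begin{equation}\label{eq-hessian}
-a^2\langle V,\mathcal{L}V\rangle+a\langle V,y^\perp\rangle-2ah\langle V,\vec H\rangle-h^2\|\vec H\|^2-\tfrac12\|y^\perp\|^2.
\end{equation}
Here $\mathcal{L}V=\Delta^\perp V-\frac12\nabla^\perp_{x^T}V+\sum_{i,j}\langle A_{ij},V\rangle A_{ij}+\frac12V$ is the stability operator \cite{cm-generic,alw}.

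Secondly, call a $1$-form $\eta$ \textbf{$\Phi$-harmonic} if $d\eta=0$ and $\dv_\Sigma(\Phi\,\eta^\sharp)=0$. For such a form \cite{li-zhang},
\begin{equation}\label{eq-eigen}
\mathcal{L}(J\eta^\sharp) \, = \, J\eta^\sharp.
\end{equation}

\begin{lemma}\label{lem-compact}
Let $\Sigma$ be a compact oriented Lagrangian shrinker in $\C^2$ with $\lambda(\Sigma)<2$. Then there exists an oriented Lagrangian shrinker $\Sigma'$, which is not a plane, with $\lambda(\Sigma')<\lambda(\Sigma)$.
\end{lemma}

\begin{proof}
The surface $\Sigma$ is connected and embedded, so it is a torus. Each cohomology class contains a unique $\Phi$-harmonic form, namely its representative of least norm, and so these forms span a space of dimension two. We may therefore choose a $\Phi$-harmonic form $\eta\neq0$ which is orthogonal to $d\theta$. Put $V:=J\eta^\sharp$. Since $\eta$ is closed, Weinstein's neighbourhood theorem provides a family of Lagrangian tori $\Sigma_s$ with normal velocity $V$ at $s=0$.

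By construction, $V$ is orthogonal to $\vec H=J\nabla\theta$. It is also orthogonal to $y^\perp=-J\nabla\langle Jy,x\rangle$ for every $y\in\C^2$, because $\eta$ is orthogonal to exact forms. By (\ref{eq-eigen}), the Hessian (\ref{eq-hessian}) is then equal to
\[ -a^2\|V\|^2-h^2\|\vec H\|^2-\tfrac12\|y^\perp\|^2. \]
On a compact surface $\vec H\not\equiv0$, and $y^\perp\not\equiv0$ for $y\neq0$. So the Hessian is negative definite, and $G$ has a strict local maximum at $(0,0,1)$.

We claim that $\lambda(\Sigma_s)<\lambda(\Sigma)$ for small $s\neq0$. If not, there are non-zero $s_j\to0$ with $\lambda(\Sigma_{s_j})\geq\lambda(\Sigma)\geq1+\veps_W$. The surfaces $\Sigma_{s_j}$ converge smoothly to the compact embedded surface $\Sigma$. Hence, uniformly in large $j$, we have $F_{y,\tau}(\Sigma_{s_j})\leq1+\veps_W/2$ whenever $(y,\tau)$ lies outside a fixed compact subset of $\C^2\times(0,\infty)$. The entropy of $\Sigma_{s_j}$ is therefore attained at points $(y_j,\tau_j)$ which subconverge to a point where $F_{y,\tau}(\Sigma)=\lambda(\Sigma)$. By (\ref{eq-equality}), this point is $(0,1)$. But then $G(s_j,y_j,\tau_j)\geq G(0,0,1)$ contradicts the strict local maximum, and the claim is proven.

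Now fix such an $s$, and run the MCF from $\Sigma_s$. This is an oriented Lagrangian flow, and since $\Sigma_s$ is closed it has a singular point at a finite time. By Theorem \ref{thm-white} and the monotonicity formula, the density at this point satisfies
\[ 1+\veps_W \, \leq \, \Theta \, \leq \, \lambda(\Sigma_s) \, < \, \lambda(\Sigma). \]
By Lemma \ref{lem-limit}, any tangent flow there is generated by an oriented Lagrangian shrinker $\Sigma'$, and $\lambda(\Sigma')=\Theta$.
\end{proof}

\subsection{The Sharp Lower Bound}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\lambda_0$ be the infimum of the entropy over all oriented Lagrangian shrinkers in $\C^2$ other than planes. By Theorem \ref{thm-white} and the example $Z$,
\[ 1+\veps_W \, \leq \, \lambda_0 \, \leq \, \Lambda \, < \, 2. \]
Applying Lemma \ref{lem-limit} and (\ref{eq-continuity}) to a minimising sequence, we see that the infimum is attained.

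Let $\Sigma$ be any oriented Lagrangian shrinker with $\lambda(\Sigma)=\lambda_0$. It is not compact, by Lemma \ref{lem-compact}, and it is not asymptotically conical, by Theorem \ref{thm-conical}. So the third alternative of Lemma \ref{lem-ends} holds. This shows that $\lambda_0=\Lambda$, and that $\Sigma$ is a unitary image of $Z$.

Finally, suppose that there are oriented Lagrangian shrinkers $\Sigma_j$ with $\lambda(\Sigma_j)>\Lambda$ and $\lambda(\Sigma_j)\to\Lambda$. By Lemma \ref{lem-limit} and (\ref{eq-continuity}), a subsequence converges locally smoothly, with multiplicity one, to an oriented Lagrangian shrinker of entropy $\Lambda$. We have just shown that this limit is a round cylinder. By Theorem \ref{thm-rigid}, so is $\Sigma_j$ for large $j$ in the subsequence, which contradicts $\lambda(\Sigma_j)>\Lambda$. This proves the existence of $\veps_0$, which we take to be less than $2-\Lambda$.
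\end{proof}

\subsection{Singularities of Low Density}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
Let $(x_0,T)$ be a singular point with $\Theta(x_0,T)<\Lambda+\veps_0$. By Theorem \ref{thm-white}, $\Theta(x_0,T)>1$. By Lemma \ref{lem-limit}, each tangent flow is therefore generated by an oriented Lagrangian shrinker of entropy $\Theta(x_0,T)$ which is not a plane. Theorem \ref{thm-main} shows that it is a round cylinder, and that $\Theta(x_0,T)=\Lambda$. This proves the assertions about the flow. The constant $\Lambda$ is optimal, since the flow of the product torus $S^1(1)\times S^1(2)$ has singular points of density $\Lambda$.

Next, let $L$ be a closed oriented Lagrangian surface, and suppose that $\lambda(L)\leq\Lambda$. Its flow $L_t$ has a singular point $(x_0,T)$, and by the above,
\[ \Lambda \, \leq \, \Theta(x_0,T) \, \leq \, F_{x_0,T}(L) \, \leq \, \Lambda. \]
So equality holds in the monotonicity formula, and $L_t$ shrinks self-similarly to $x_0$. It therefore coincides, up to translation, with its tangent flow. This is a cylinder, which contradicts the compactness of $L$.

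It remains to show that this bound is sharp. For the Lagrangian tori $S^1(1)\times S^1(R)$, the functional $F_{y,\tau}$ is the product of the one-dimensional Gaussian integrals over the two circles, each of which is at most $\Lambda$. If $\tau\leq R$, the second factor is at most $1+o(1)$ as $R\to\infty$, uniformly in $y$ and $\tau$. If $\tau\geq R$, the first factor is at most $\sqrt{\pi/R}$. Hence $\lambda(S^1(1)\times S^1(R))\to\Lambda$ as $R\to\infty$.
\end{proof}

\end{document}
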